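\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{Question}{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\fp}{FP}
\DeclareMathOperator{\PD}{PD}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title[Coherence of left-orderable duality groups]{On the coherence of left-orderable Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely presented left-orderable Poincar\'e duality groups of dimension three are coherent. Without finite presentability, we show that they are homologically coherent. It follows that an arbitrary finitely presented $\PD_3$ group is coherent if and only if all of its subgroups of infinite index are left-orderable. In dimension $n$, we show that every left-orderable subgroup of type $\fp_{n-2}$ of a $\PD_n$ group is of type $\fp$.
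\end{abstract}

\maketitle

\section{Introduction}

A {\bf $\PD_n$ group} is a group satisfying the same homological duality as a closed aspherical $n$-manifold. Every $\PD_2$ group is a surface group \cite{EM80,EL83}, and a well-known problem of Wall asks whether every $\PD_3$ group is a 3-manifold group \cite{Wa04}. One of the first tests for this is Scott's theorem \cite{Sc73} that 3-manifold groups are {\bf coherent}: their finitely generated subgroups are finitely presented. It is an open question whether $\PD_3$ groups are coherent, or even {\bf homologically coherent}, meaning that their finitely generated subgroups are of type $\fp_2(\Z)$. We refer to Hillman \cite{Hi16}, where the latter property is called almost coherence.

Much depends on this question. Kapovich--Kleiner \cite{KK05} showed that a one-ended subgroup of infinite index and of type $\fp_2$ behaves like the fundamental group of a compact 3-manifold with incompressible boundary. In particular, it contains surface groups. They conjectured that finite generation suffices, and they identified this as a step towards Haken hierarchies for $\PD_3$ groups. The Tits alternative of Boileau--Boyer \cite{BB19} also has homological coherence as a hypothesis. The hypothesis has been verified for special subgroups, such as finitely generated kernels of epimorphisms to $\Z$ \cite{HK07}. In another direction, Heim--Thomas \cite{HT26} recently deduced finite presentability of the ambient group from the existence of suitable quasimorphisms.

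We answer the question for {\bf left-orderable} groups, that is, for groups with a total order invariant under left multiplication. A countable group is left-orderable precisely when it acts faithfully on the line preserving orientation. The fundamental group of every closed orientable aspherical 3-manifold with positive first Betti number has this property \cite{BRW05}.

\begin{teo}\label{main}
Let $G$ be a $\PD_3$ group and let $H$ be a finitely generated left-orderable subgroup of $G$.
\begin{enumerate}
\item $H$ is of type $\fp$.
\item If $G$ is finitely presented, then so is $H$.
\end{enumerate}
In particular, a virtually left-orderable $\PD_3$ group is homologically coherent, and it is coherent if it is finitely presented.
\end{teo}

We do not settle the question for all $\PD_3$ groups. However, Theorem \ref{equivalence} below shows that the general question is itself one about orders.

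\subsection{Homological finiteness}

The first part of Theorem \ref{main} is the lowest case of a statement that holds in every dimension.

\begin{teo}\label{higher}
Let $G$ be a $\PD_n$ group with $n\geqslant 3$. Every left-orderable subgroup of $G$ of type $\fp_{n-2}$ is of type $\fp$.
\end{teo}

For example, a finitely presented left-orderable subgroup of the fundamental group of a closed aspherical 4-manifold is of type $\fp$. Here finite generation would not be enough. A product of two orientable hyperbolic surface groups is left-orderable and contains $F_2\times F_2$, which has finitely generated subgroups that are not of type $\fp_2$ \cite{BB97}.

Kropholler--Linnell--L\"uck \cite{KLL09} recognised finitely generated projective modules by their von Neumann dimension, assuming the Atiyah conjecture. Jaikin-Zapirain--Linton \cite{JZL25} developed this into a criterion over division rings. They used it to prove homological coherence for locally indicable groups of cohomological dimension two with vanishing second $L^2$-Betti number. See \cite{FLS26} for a converse among RFRS groups.

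Two things prevent a direct application of these results. First, the embedding of group algebras of left-orderable groups in division rings is Malcev's problem, which to our knowledge is open. We replace it with a theorem of Linnell \cite{Li92} about single elements of the group algebra. Second, we need control of an $L^2$-Betti number of the subgroup. This is supplied by the following estimate, which requires no order. We write $d(H)$ for the least size of a generating set of $H$.

\begin{teo}\label{bound}
Let $G$ be an orientable $\PD_n$ group with $n\geqslant 2$. If $H$ is a finitely generated subgroup of infinite index, then $b^{(2)}_{n-1}(H)\leqslant d(H)$.
\end{teo}

\subsection{Coherence and orderability}

A group is {\bf locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. Such groups are left-orderable \cite{BH72}, but the converse fails in general. Inside $\PD_3$ groups the two properties are tied to each other and to coherence.

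\begin{teo}\label{equivalence}
The following are equivalent for a $\PD_3$ group $G$.
\begin{enumerate}
\item $G$ is homologically coherent.
\item Every subgroup of infinite index is locally indicable.
\item Every subgroup of infinite index is left-orderable.
\item For every subgroup $H$ of infinite index, the non-zero elements of $\Z[H]$ act injectively on $\ell^2(H)$.
\end{enumerate}
If $G$ is finitely presented, these conditions hold if and only if $G$ is coherent.
\end{teo}

Theorem \ref{main} also makes the conclusions of Kapovich--Kleiner available for all finitely generated subgroups of left-orderable $\PD_3$ groups.

\begin{cor}\label{surfaces}
Let $G$ be a virtually left-orderable $\PD_3$ group.
\begin{enumerate}
\item A finitely generated subgroup of infinite index is free or contains the fundamental group of a closed aspherical surface.
\item If $G$ acts on a tree without a global fixed point, then $G$ contains such a surface group.
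\item If $G$ maps onto $\Z$, then $G$ is locally indicable.
\end{enumerate}
\end{cor}

Section \ref{sect:prel} collects what we need about duality groups and affiliated operators. Section \ref{sect:crit} contains the criterion for type $\fp$. In Section \ref{sect:hom} we describe the homology of a subgroup in degree $n-1$ and prove Theorems \ref{bound} and \ref{higher}. Section \ref{sect:fp} passes to finite presentations and completes the proof of Theorem \ref{main}. Theorem \ref{equivalence} and Corollary \ref{surfaces} are proved in Section \ref{sect:appl}, and Section \ref{sect:final} lists some questions that remain.

\section{Preliminaries}\label{sect:prel}

\subsection{Notation}

Finiteness properties and cohomological dimension are taken over $\Z$. Coefficient modules are left modules, and homology is computed from resolutions by right modules. For a non-empty $H$-set $E$, we denote by $\Delta(E)$ the kernel of the augmentation $\Z[E]\to\Z$.

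We use the following standard facts without comment; see \cite[Chapter VIII]{Br82}. A group of type $\fp_m$ and cohomological dimension at most $m$ is of type $\fp$. Among torsion-free groups, type $\fp$ and finite presentability pass both to and from subgroups of finite index.

By the theorems of Grushko and Stallings, a finitely generated torsion-free group is a free product of a free group and finitely many finitely generated one-ended groups. We call the latter its {\bf one-ended factors}. They are retracts, so they are of type $\fp_2$ when the whole group is.

\subsection{Poincar\'e duality groups}

A $\PD_n$ group $G$ is torsion-free and of type $\fp$, and it is one-ended if $n\geqslant 2$. Its subgroups of finite index are $\PD_n$ groups. It has an {\bf orientable} subgroup $G^+$ of index at most two, for which there are isomorphisms
\[
H^k(G^+;L)\cong H_{n-k}(G^+;L),
\]
natural in the module $L$. We need two further results.

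\begin{teo}[Strebel \cite{St77}]\label{strebel}
A subgroup of infinite index in a $\PD_n$ group has cohomological dimension at most $n-1$.
\end{teo}

The second combines the characterisation of $\PD_n$ pairs by their dualising module, due to Bieri--Eckmann \cite[Sections 4 and 6]{BE78}, with the classification of $\PD_2$ groups \cite{EM80,EL83}.

\begin{teo}\label{pairs}
Let $H$ be a one-ended group of type $\fp$ with $\cd H=2$. Suppose that $H^2(H;\Z[H])\cong\Delta(E)$ for an $H$-set $E$ with finitely many orbits. Then the stabiliser of each point of $E$ is the fundamental group of a closed orientable aspherical surface. Moreover,
\[
H^k(H;M)\cong H_{2-k}(H;\Delta(E)\otimes_\Z M)
\]
for all $k$ and all modules $M$.
\end{teo}

\subsection{Affiliated operators and left orders}

The algebra of affiliated operators $\U(H)$ is the Ore localisation of the group von Neumann algebra $\mathcal N(H)$ at its non-zero-divisors. Every $\U(H)$-module has a dimension in $[0,\infty]$. Dimension is additive on short exact sequences, and $\dim\U(H)^m=m$. We have
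\[
b_k^{(2)}(H)=\dim H_k(H;\U(H)),
\]
where $H$ acts on $\U(H)$ from the left and the homology is a right $\U(H)$-module. These facts can be found in \cite[Chapter 8]{Lu02}.

An element of $\CC[H]$ is invertible in $\U(H)$ if and only if multiplication by it on $\ell^2(H)$ is injective, or equivalently has dense image. The side on which it multiplies does not matter. We say that $H$ has {\bf no analytic zero divisors} if every non-zero element of $\Z[H]$ is invertible in $\U(H)$. This property passes to subgroups.

\begin{lem}\label{invariants}
If $S$ is an infinite subgroup of $H$, then $\U(H)^S=0$.
\end{lem}

\begin{proof}
Suppose that $ab^{-1}$ is fixed by $S$, where $a,b\in\mathcal N(H)$. Then $a$ is fixed by $S$. The vector of $\ell^2(H)$ corresponding to $a$ is therefore constant on the cosets $Sh$. These are infinite, so $a=0$.
\end{proof}

The next result is due to Linnell \cite{Li92}. It is the only place where orders enter the proof of Theorem \ref{main}, so we give the argument.

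\begin{teo}[Linnell]\label{linnell}
A left-orderable group has no analytic zero divisors.
\end{teo}

\begin{proof}
Fix a left order on $H$ and let $0\neq a\in\CC[H]$. After multiplying $a$ on the left by an element of $H$, we may assume that the largest element of its support is $1$. Let $V\subseteq\ell^2(H)$ be the closed span of $\{ga: g\in H\}$, and let $V_-$ be the closed span of $\{ga:g<1\}$. Denote by $w$ the component of $a$ orthogonal to $V_-$.

Every vector of $V_-$ vanishes at $1$. Hence $w(1)=a(1)\neq 0$. If $g<1$, then $ga\in V_-$ and $gV_-\subseteq V_-$, so $gw\in V_-$ is orthogonal to $w$. It follows that the vectors $gw$, for $g\in H$, are pairwise orthogonal. They span a copy of $\ell^2(H)$ inside $V$. Thus $V$ has von Neumann dimension one, and so $V=\ell^2(H)$. This says that right multiplication by $a$ has dense image.
\end{proof}

\section{A criterion for type FP}\label{sect:crit}

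The following lemma is a version of \cite[Lemma 4]{KLL09} and \cite[Lemma 3.1]{JZL25}. The only matrices that occur in the proof are triangular, which is why no division ring is needed.

\begin{lem}\label{projective}
Let $H$ be a group with no analytic zero divisors and let $P$ be a projective right $\Z[H]$-module. If $P\otimes_{\Z[H]}\U(H)$ has finite dimension, then $P$ is finitely generated.
\end{lem}

\begin{proof}
Write $P$ as a direct summand of a free module with basis $(e_i)_{i\in I}$. Let $c_i\colon P\to\Z[H]$ be the coordinate maps. Suppose that $P$ is not finitely generated. Then $P$ is not contained in the span of finitely many $e_i$, since otherwise it would be a retract of that span.

Each element of $P$ has only finitely many non-zero coordinates. We can therefore choose, inductively, elements $p_k\in P$ and indices $i_k\in I$ such that
\[
c_{i_k}(p_k)\neq 0\qquad\text{and}\qquad c_{i_k}(p_j)=0\ \text{ for all } j<k.
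\]
The map $(c_{i_1},\dots,c_{i_m})\colon P\to\Z[H]^m$ sends $p_1,\dots,p_m$ to the columns of a triangular matrix with non-zero diagonal entries. This matrix is invertible over $\U(H)$. Hence $P\otimes_{\Z[H]}\U(H)$ maps onto $\U(H)^m$ for every $m$, and its dimension is infinite.
\end{proof}

\begin{cor}\label{criterion}
Let $m\geqslant 2$ and let $H$ be a group of type $\fp_{m-1}$ with $\cd H\leqslant m$ and with no analytic zero divisors. If $b_m^{(2)}(H)<\infty$, then $H$ is of type $\fp$.
\end{cor}

\begin{proof}
There is a resolution
\[
0\to P\to L_{m-1}\to\dots\to L_0\to\Z\to 0
\]
in which each $L_i$ is finitely generated and free and $P$ is projective. It gives an exact sequence
\[
0\to H_m(H;\U(H))\to P\otimes_{\Z[H]}\U(H)\to L_{m-1}\otimes_{\Z[H]}\U(H).
\]
The middle term has finite dimension because its two neighbours do. By Lemma \ref{projective}, $P$ is finitely generated.
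\end{proof}

\section{The homology of subgroups in codimension one}\label{sect:hom}

Throughout this section, $G$ is an orientable $\PD_n$ group with $n\geqslant 2$, and $H$ is a non-trivial finitely generated subgroup of infinite index. We express $H_{n-1}(H;-)$ in terms of the components left after removing a neighbourhood of $H$ from $G$. This is a form of the coarse Alexander duality of Kapovich--Kleiner \cite{KK05}, and it is close to the treatment of relative ends by Kropholler--Roller \cite{KR89}. We need it with arbitrary coefficients and with no finiteness assumption beyond finite generation.

\subsection{Complementary components}

Let $\Gamma$ be the Cayley graph of $G$ with respect to a finite generating set that contains a generating set of $H$. The group $G$ acts on $\Gamma$ from the left. Let $N_r\subset G$ be the set of vertices at distance at most $r$ from $H$. It consists of finitely many cosets $Hx$ and spans a connected subgraph.

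Denote by $E_r$ the set of components of the subgraph spanned by $G\setminus N_r$. This is a non-empty $H$-set, and inclusion defines $H$-maps $E_s\to E_r$ for $s\geqslant r$. We write $S_C$ for the stabiliser in $H$ of $C\in E_r$.

\begin{lem}\label{components}
The set $E_r$ has finitely many $H$-orbits. If $C\in E_r$ is infinite, then $S_C$ is infinite.
\end{lem}

\begin{proof}
Put $\partial C=C\cap N_{r+1}$. This set is non-empty, and $N_{r+1}$ has finitely many $H$-orbits, which proves the first claim.

If $x$ and $hx$ both lie in $\partial C$, then $h\in S_C$. Hence $S_C$ has finitely many orbits on $\partial C$. If $S_C$ is finite, then $\partial C$ is a finite set separating $C\setminus\partial C$ from the infinite connected set $N_r$. Since $G$ is one-ended, $C$ must be finite.
\end{proof}

\subsection{Two descriptions of the homology}

\begin{pro}\label{description}
Let $M$ be a $\Z[H]$-module.
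\begin{enumerate}
\item There is an isomorphism, natural in $M$,
\[
H_{n-1}(H;M)\cong\varinjlim_r\Hom_{\Z[H]}(\Delta(E_r),M).
\]
\item There is a map $H_{n-1}(H;M)\to H^1(H;M)$, natural in $M$. It is injective if $M^S=0$ for every infinite subgroup $S$ of $H$.
\end{enumerate}
\end{pro}

\begin{proof}
By Shapiro's lemma and Poincar\'e duality,
\[
H_{n-1}(H;M)\cong H_{n-1}(G;\Ind_H^GM)\cong H^1(G;\Ind_H^GM).
\]
We identify $\Ind_H^GM$ with the set of $H$-equivariant functions $f\colon G\to M$ that are supported in some $N_r$. The action of $G$ is $(gf)(x)=f(xg)$.

Let $\mathcal A$ be the group of all functions $f\colon G\to M$ with the following two properties.
\begin{enumerate}
\item[(a)] There is a function $c_f\colon H\to M$ such that $f(hx)=hf(x)+c_f(h)$ for all $h\in H$ and $x\in G$.
\item[(b)] For some $r$, the function $f$ is constant on each member of $E_r$.
\end{enumerate}
The function $c_f$ in (a) is automatically a derivation.

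Each $f\in\mathcal A$ defines a derivation $\delta\colon G\to\Ind_H^GM$ by
\[
\delta(g)(x)=f(xg)-f(x).
\]
Indeed, $\delta(g)$ is equivariant by (a), and by (b) it is supported in $N_{r+|g|}$. Conversely, a derivation $\delta$ arises in this way from $f(x)=\delta(x)(1)$. For this $f$, property (a) holds with $c_f=f|_H$, and (b) holds as soon as $N_r$ contains the supports of the values of $\delta$ on the generators. The derivation determines $f$ up to a constant. It is inner exactly when $f$ lies in the subgroup $\mathcal B$ generated by $\Ind_H^GM$ and the constant functions. Therefore
\[
H_{n-1}(H;M)\cong\mathcal A/\mathcal B,
\]
naturally in $M$.

(1) Let $f\in\mathcal A$ and let $r$ be as in (b). By (a), the rule $C-C'\mapsto f(C)-f(C')$ is a $\Z[H]$-homomorphism $\Delta(E_r)\to M$. This defines a map from $\mathcal A$ to the direct limit, and the map vanishes on $\mathcal B$.

Suppose that $f$ maps to zero. Then $f$ is constant on $G\setminus N_r$ for some $r$, and we may assume that this constant is zero. Applying (a) to a point $x\notin N_r$ gives $c_f=0$. Hence $f\in\Ind_H^GM$.

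For surjectivity, let $\theta\colon\Delta(E_r)\to M$ be a homomorphism and fix $C_0\in E_r$. The function $c(h)=\theta(hC_0-C_0)$ is a derivation. For $x\in C\in E_r$, put $f(x)=\theta(C-C_0)$. For $x=ht\in N_r$, where $t$ runs through representatives of the $H$-orbits in $N_r$, put $f(x)=c(h)$. Then $f\in\mathcal A$ with $c_f=c$, and $f$ maps to $\theta$.

(2) Send $f$ to the class of $c_f$. Adding a constant to $f$ changes $c_f$ by an inner derivation, and every inner derivation occurs in this way. Also $c_f=0$ for $f\in\Ind_H^GM$. So we obtain a map $\mathcal A/\mathcal B\to H^1(H;M)$.

Suppose that $f$ represents an element of its kernel. After adding a constant, $f$ is $H$-equivariant. Let $r$ be as in (b). The value of $f$ on $C\in E_r$ is then fixed by $S_C$. By Lemma \ref{components} and the hypothesis on $M$, this value is zero whenever $C$ is infinite. The finite members of $E_r$ form finitely many $H$-orbits, so they all lie in some $N_s$ with $s\geqslant r$. Thus $f$ is supported in $N_s$ and belongs to $\Ind_H^GM$.
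\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
The statement is clear for the trivial subgroup. Otherwise, Lemma \ref{invariants} and Proposition \ref{description}(2) give an injection
\[
H_{n-1}(H;\U(H))\to H^1(H;\U(H)).
\]
By naturality, it is a homomorphism of right $\U(H)$-modules. A derivation is determined by its values on a generating set, so the target is a subquotient of $\U(H)^{d(H)}$. Comparing dimensions gives the bound.
\end{proof}

We now drop the standing assumptions of this section. By Theorem \ref{linnell}, the following result contains Theorems \ref{higher} and \ref{main}(1).

\begin{teo}\label{typeFP}
Let $G$ be a $\PD_n$ group with $n\geqslant 3$, and let $H\leqslant G$ be a subgroup of type $\fp_{n-2}$ with no analytic zero divisors. Then $H$ is of type $\fp$.
\end{teo}

\begin{proof}
Subgroups of finite index are of type $\fp$, so assume that $H$ has infinite index. Replacing $G$ by $G^+$ and $H$ by $H\cap G^+$, we may assume that $G$ is orientable. Since $n\geqslant 3$, the group $H$ is finitely generated, and Theorem \ref{bound} gives $b_{n-1}^{(2)}(H)<\infty$. By Theorem \ref{strebel}, $\cd H\leqslant n-1$. Now apply Corollary \ref{criterion} with $m=n-1$.
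\end{proof}

\section{Peripheral subgroups and finite presentations}\label{sect:fp}

The results of this section about subgroups of type $\fp_2$ are essentially those of Kapovich--Kleiner \cite{KK05}, who work with actions on coarse $\PD(3)$ spaces. For subgroups of $\PD_3$ groups they follow quickly from Proposition \ref{description}, and we derive them in the form we need.

We keep the notation of Section \ref{sect:hom}. A component $C\in E_r$ is {\bf deep} if it is not contained in any $N_s$. Let $F_r\subseteq E_r$ be the set of deep components.

\begin{pro}\label{peripheral}
Let $G$ be an orientable $\PD_3$ group and let $H$ be a one-ended subgroup of infinite index and of type $\fp_2$. For all sufficiently large $r$, the set $F_r$ is non-empty and $S_C$ is the fundamental group of a closed orientable aspherical surface for every $C\in F_r$. Moreover, $\chi(H)\leqslant 0$.
\end{pro}

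\begin{proof}
By Lemma \ref{components}, for each $r$ there is $s\geqslant r$ such that $N_s$ contains every member of $E_r\setminus F_r$. This has two consequences.

First, the image of $E_s\to E_r$ lies in $F_r$. So the inverse systems $(E_r)$ and $(F_r)$ are interleaved, and we may replace $E_r$ by $F_r$ in Proposition \ref{description}(1).

Second, the map $F_t\to F_r$ is surjective for every $t\geqslant r$. Indeed, a deep member of $E_r$ contains vertices arbitrarily far from $H$, and all vertices far enough from $H$ lie in deep members of $E_t$.

Write $\Delta_r=\Delta(F_r)$, and let $\pi_{t,r}\colon\Delta_t\to\Delta_r$ be the induced surjections.

By Theorem \ref{strebel}, $H$ has a resolution $0\to P_2\to P_1\to P_0\to\Z\to0$ by finitely generated projective modules. Since $H$ is one-ended, it is not free, and so $\cd H=2$. Put
\[
D=H^2(H;\Z[H])=\operatorname{coker}(P_1^*\to P_2^*).
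\]
Using $P_i\otimes_{\Z[H]}M\cong\Hom_{\Z[H]}(P_i^*,M)$, we get $H_2(H;M)\cong\Hom_{\Z[H]}(D,M)$. Hence there is a natural isomorphism
\[
\Phi\colon\Hom_{\Z[H]}(D,M)\to\varinjlim_r\Hom_{\Z[H]}(\Delta_r,M).
\]
The transition maps in this direct limit are injective.

Let $\theta\colon\Delta_r\to D$ represent $\Phi(\mathrm{id}_D)$. By naturality, $\Phi(\alpha)$ is represented by $\alpha\circ\theta$ for every $\alpha\colon D\to M$. Given $t\geqslant r$, choose $\alpha\colon D\to\Delta_t$ such that $\Phi(\alpha)$ is the class of the identity of $\Delta_t$. Then
\[
\alpha\circ\theta\circ\pi_{t,r}=\mathrm{id}_{\Delta_t},
\]
so $\pi_{t,r}$ is injective. The system $(\Delta_t)$ is therefore constant from $r$ onwards, and $D\cong\Delta_t$ for all $t\geqslant r$. The claim about stabilisers now follows from Theorem \ref{pairs}.

Let $S_1,\dots,S_k$ be the stabilisers of representatives of the $H$-orbits in $F_r$. Consider the long exact sequence in homology of
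\[
0\to\Delta_r\otimes\Q\to\Q[F_r]\to\Q\to0.
\]
By Shapiro's lemma, the middle module has homology $\bigoplus_iH_*(S_i;\Q)$. By Theorem \ref{pairs}, the first module has homology $H^{2-*}(H;\Q)$. Taking Euler characteristics, we obtain
\[
2\chi(H)=\sum_{i=1}^k\chi(S_i)\leqslant0.\qedhere
\]
\end{proof}

\begin{teo}\label{promotion}
Let $G$ be a $\PD_3$ group and let $H$ be a non-trivial subgroup of infinite index and of type $\fp_2$.
\begin{enumerate}
\item $H$ maps onto $\Z$.
\item $H$ is free or contains the fundamental group of a closed aspherical surface.
\item If $G$ is finitely presented, then so is $H$.
\end{enumerate}
\end{teo}

\begin{proof}
All three statements hold for non-trivial finitely generated free groups. They also hold for $H$ if they hold for each of its one-ended factors. So we may assume that $H$ is one-ended. Put $H^+=H\cap G^+$, and note that Proposition \ref{peripheral} applies to $H^+\leqslant G^+$. This proves (2).

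The Euler characteristic of torsion-free groups of type $\fp$ is multiplicative in the index \cite[Theorem IX.6.3]{Br82}. Hence $\chi(H)\leqslant 0$, and
\[
b_1(H)=1+b_2(H)-\chi(H)\geqslant1.
\]
This proves (1).

For (3), we may assume that $G=G^+$. Choose the generating set of $G$ so large that filling in every triangle of $\Gamma$ gives a simply connected simplicial complex $X$. Let $r$ be as in Proposition \ref{peripheral}, and let $N$ be the set of vertices lying in no member of $F_r$. Then $N$ is contained in some $N_s$, so it has finitely many $H$-orbits.

Let $q\colon G\to N\sqcup F_r$ be the map that is the identity on $N$ and sends every other vertex to the component containing it. Let $Y$ be the simplicial complex with vertex set $N\sqcup F_r$ whose simplices are the images under $q$ of the simplices of $X$. The group $H$ acts on $Y$.

Vertices in different members of $F_r$ are not adjacent. So every simplex of $Y$ of positive dimension is the image of a simplex of $X$ with a vertex in $N$. Since $X$ is locally finite, $Y$ has finitely many $H$-orbits of simplices. Edge stabilisers are trivial, because $H$ is torsion-free and acts freely on $N$. Vertex stabilisers are trivial or are surface groups.

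The fibres of $q$ span connected subgraphs of $X$, and each edge of $Y$ is the image of an edge of $X$. Hence every edge loop in $Y$ is, up to repetition of vertices, the image of an edge loop in $X$. It follows that $Y$ is simply connected.

By a theorem of Brown \cite{Br84}, a group is finitely presented if it acts cocompactly on a simply connected complex with finitely presented vertex stabilisers and finitely generated edge stabilisers. Thus $H$ is finitely presented.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Theorems \ref{linnell} and \ref{typeFP}. Part (2) is clear if $H$ is trivial or has finite index. In the remaining case it follows from part (1) and Theorem \ref{promotion}(3).

Finally, let $G_0$ be a left-orderable subgroup of finite index in $G$, and let $K\leqslant G$ be finitely generated. Then $K\cap G_0$ is finitely generated, left-orderable and of finite index in $K$. Both conclusions pass from $K\cap G_0$ to $K$.
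\end{proof}

\section{Applications}\label{sect:appl}

\subsection{Characterising coherence}

\begin{proof}[Proof of Theorem \ref{equivalence}]
Assume (1). A non-trivial finitely generated subgroup of infinite index is of type $\fp_2$, so it maps onto $\Z$ by Theorem \ref{promotion}(1). This gives (2). The theorem of Burns--Hale \cite{BH72} shows that (2) implies (3), and Theorem \ref{linnell} shows that (3) implies (4).

Assume (4). Finitely generated subgroups of infinite index are of type $\fp$ by Theorem \ref{typeFP}, and subgroups of finite index are $\PD_3$ groups. This gives (1).

If $G$ is finitely presented, then (1) implies coherence by Theorem \ref{promotion}(3). The converse holds for every group.
\end{proof}

\subsection{Surface subgroups and splittings}

\begin{proof}[Proof of Corollary \ref{surfaces}]
The group $G$ is homologically coherent by Theorem \ref{main}. So (1) follows from Theorem \ref{promotion}(2).

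For (2), subdivide the tree so that there are no inversions, and pass to a cocompact invariant subtree. Since $G$ is of type $\fp_2$, this subtree receives an equivariant map from a cocompact $G$-tree $\mathcal T$ with finitely generated vertex and edge stabilisers; see \cite[Theorem 4.4]{JZL25}, and \cite{DD89} for an earlier version.

There is no global fixed point in $\mathcal T$, so all stabilisers have infinite index in $G$. By Theorem \ref{strebel}, they have cohomological dimension at most two. If every edge stabiliser were free, the Mayer--Vietoris sequence would give $\cd G\leqslant2$. So some edge stabiliser is not free, and (1) applies to it.

For (3), let $K$ be a non-trivial finitely generated subgroup. If $K$ has infinite index, it maps onto $\Z$ by Theorem \ref{promotion}(1). If it has finite index, its image under an epimorphism $G\to\Z$ is non-trivial.
\end{proof}

\subsection{Groups of dimension two}

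Corollary \ref{criterion} also allows local indicability to be weakened to left-orderability in \cite[Theorem 1.2(2)]{JZL25}. The argument is that of \cite[Theorem 3.11]{JZL25}, with Corollary \ref{criterion} in place of the Atiyah conjecture.

\begin{teo}
Let $G$ be a left-orderable group with $\cd G=2$ and $b_2^{(2)}(G)=0$. Then $G$ is homologically coherent and locally indicable.
\end{teo}

\begin{proof}
Let $H$ be a non-trivial finitely generated subgroup. By \cite[Theorem 3.9]{JZL25}, vanishing of the $L^2$-Betti number in the top dimension passes to subgroups, so $b_2^{(2)}(H)=0$. By Theorem \ref{linnell} and Corollary \ref{criterion}, $H$ is of type $\fp$.

For groups of cohomological dimension at most two, the von Neumann dimension of a finitely generated projective module equals the rank of its coinvariants \cite[Theorem 8]{Ec01}. Therefore $\chi(H)=-b_1^{(2)}(H)\leqslant0$, and so $b_1(H)\geqslant1$.
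\end{proof}

\section{Final remarks and questions}\label{sect:final}

Theorem \ref{bound} holds for all finitely generated subgroups of infinite index. Hence, for such a subgroup $H$ of an arbitrary $\PD_3$ group, the relation module is a projective $\Z[H]$-module of finite von Neumann dimension. If $H$ is not of type $\fp_2$, the proof of Lemma \ref{projective} produces non-zero elements of $\Z[H]$ of arbitrarily small von Neumann rank. By Theorem \ref{equivalence}, the part of the problem that we leave open is exactly the following.

\begin{Question}
Can a subgroup of infinite index in a $\PD_3$ group have analytic zero divisors?
\end{Question}

Two weakenings of left-orderability suggest themselves. The proof of Theorem \ref{linnell} does not apply to either of them.

\begin{Question}
Is a $\PD_3$ group homologically coherent if it acts faithfully on the circle? What if it has the unique product property?
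\end{Question}

\end{document}
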